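\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}

\title[Ma\~n\'e's conjecture for twist maps]{Ma\~n\'e's conjecture in the smooth topology for twist maps of the annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Fix a smooth exact twist map of the annulus, with generating function $S(x,x')$, and a cohomology class. We prove that, for a $C^\infty$ open and dense set of potentials $V$ on the circle, the Aubry set of $S(x,x')+V(x)$ in that class is one hyperbolic periodic orbit. This is Ma\~n\'e's conjecture for such maps, which was known in the $C^2$ topology. The main step is to construct potentials that act as a change of cohomology class near an invariant circle which is only known to be Lipschitz. An example shows that, already in the $C^4$ topology, the periodic orbit cannot always be chosen among the orbits of the unperturbed map.
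\end{abstract}

\maketitle

\section{Introduction}

Ma\~n\'e \cite{Man96,Man97} proved that a Tonelli Lagrangian has a unique minimizing measure in a given cohomology class once a $C^\infty$ generic potential is added to it. He conjectured that this measure is generically carried by a periodic orbit. Du, Su and Thieullen \cite{DST1,DST2} have recently proved the conjecture in the $C^2$ topology, for flows as well as for twist maps. Here we treat twist maps of the annulus in the $C^\infty$ topology, the one in which the conjecture was stated.

Let $\T=\R/\Z$ and let $\mathbb{A}=\R^2/\Z(1,1)$ be the annulus. Its points, and their lifts, are written $z=(x,x')$. Throughout, $S:\R^2\to\R$ is a $C^\infty$ function with the following properties.

\begin{itemize}
\item[(H1)] \textbf{Periodicity}. $S(x+1,x'+1)=S(x,x')$.
\item[(H2)] \textbf{Twist}. $\partial_{12}S<0$, and all the maps $x'\mapsto\partial_1S(x,x')$ and $x\mapsto\partial_2S(x,x')$ are onto $\R$.
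\item[(H3)] \textbf{Superlinearity}. $S(x,x')/|x'-x|\to+\infty$ as $|x'-x|\to+\infty$.
\end{itemize}

Condition (H3) follows from the other two \cite[Lemma 2.6]{DST1}. For a potential $V\in C^2(\T)$ put $S_V(x,x')=S(x,x')+V(x)$. The Euler-Lagrange equation for a configuration $(x_j)_{j\in\Z}$ of real numbers is
\begin{equation}\label{EL}
\partial_2S(x_{j-1},x_j)+\partial_1S(x_j,x_{j+1})+V'(x_j)=0.
\end{equation}
It defines a diffeomorphism $F_V:(x_0,x_1)\mapsto(x_1,x_2)$ of $\mathbb{A}$. In the coordinates $(x,-\partial_1S_V(x,x'))$, this is the exact symplectic twist map generated by $S_V$.

A configuration is \emph{periodic} if $x_{j+q}=x_j+p$ for all $j$, for some integers $p$ and $q\geq1$. Given a cohomology class $c\in\R$, its action is $\sum_{j=0}^{q-1}S_V(x_j,x_{j+1})-cp$. Let $m(V,c)$ be the infimum, over all periodic configurations, of the action divided by $q$.

\begin{definition}[Aubry set]
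The Aubry set $\A(V,c)$ is the set of points $(x_0,x_1)\in\mathbb{A}$ which, for every $\varepsilon>0$, extend to a periodic configuration, of some period $q$, with action less than $q\,m(V,c)+\varepsilon$.
\end{definition}

This set is compact, nonempty and $F_V$-invariant, and it supports every minimizing measure of class $c$. Write
\[
\mathcal{O}_c=\{V\in C^2(\T)\ |\ \A(V,c)\text{ is one hyperbolic periodic orbit of }F_V\}.
\]
For twist maps of the annulus, the best result so far is the following.

\begin{theorem}[\cite{DST1,DST2}]\label{old}
For each $c\in\R$, the set $\mathcal{O}_c$ is open and dense in $C^2(\T)$.
\end{theorem}

In finer topologies a new difficulty appears, since invariant circles with Diophantine rotation number may survive all small perturbations. Our main result says that the conclusion holds nevertheless.

\begin{theorem}\label{main}
Let $S$ be a $C^\infty$ function satisfying (H1)-(H3), let $c\in\R$ and let $r\in\{2,3,\dots,\infty\}$. Then $\mathcal{O}_c\cap C^r(\T)$ is open and dense in $C^r(\T)$.
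\end{theorem}

The proof shows that the condition $V\in\mathcal{O}_c$ is open jointly in $(V,c)$. Baire's theorem therefore gives a statement covering both forms of Ma\~n\'e's conjecture.

\begin{corollary}
Let $\mathcal{C}\subset\R$ be countable. For $V$ in a residual subset of $C^\infty(\T)$, the classes $c$ for which $\A(V,c)$ is one hyperbolic periodic orbit form an open and dense set containing $\mathcal{C}$.
\end{corollary}

Earlier work on the conjecture falls into two groups.

\vskip0.1cm
\noindent I. {\em Results for a prescribed cohomology class}:
\vskip0.1cm

Contreras and Iturriaga \cite{CI} showed that a periodic minimizing orbit of a generic Lagrangian is hyperbolic. Figalli and Rifford \cite{FR} closed Aubry sets by $C^1$ small potentials, and by $C^2$ small ones under a regularity assumption on subsolutions. On surfaces, Contreras, Figalli and Rifford \cite{CFR} obtained $C^2$ generic hyperbolicity, and Contreras \cite{Con} obtained $C^2$ generic periodicity. The paper \cite{DST2} covers all dimensions in the $C^2$ topology. For twist maps of the annulus, \cite{DST1} also closes a minimal Aubry set by a $C^\infty$ small potential, provided that this set is hyperbolic. As both of these papers point out, the problem for maps is not a special case of the one for time-periodic Lagrangians. A potential $V(x,t)$ changes the generating function by a function of two variables, whereas only functions of one variable are allowed here.

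\vskip0.1cm
\noindent II. {\em Results in which the class is allowed to vary}:
\vskip0.1cm

The weaker form of the conjecture asks for periodicity in an open and dense set of classes; see Massart \cite{Mas} for its relation to the strong form. It was studied by Osuna \cite{Osu} for time-periodic Lagrangians on the circle, and by Bessi and Massart \cite{BM} for variational problems of codimension one. In one degree of freedom, a small change of class makes the rotation number rational, by Mather's differentiability theorem \cite{Mat90}.

\vskip0.1cm

To prove Theorem \ref{main} we make a potential do the work of a change of class. If the projected Aubry set has a gap, a potential that is locally constant near it suffices. This device is taken from the hyperbolic case in \cite{DST1}. The real problem is an Aubry set that fills an invariant circle for every nearby potential. We do not know that such a circle is smooth, so KAM normal forms are not available. We show instead that some arc of length $\delta$ of the circle lies within $O(\delta^{5/4})$ of a line. Along this line we construct an approximate abelian relation, in the sense of web geometry \cite{BB}, between the foliations $\{x_j=\mathrm{const}\}$. The relation yields a potential of $C^r$ norm $O(\delta^{-r})$ whose average computes the rotation number near the circle. The error on the circle is $O(\delta^{N/4})$, with $N$ as large as we wish.

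Section 2 recalls the facts that we use from Aubry-Mather theory and contains this construction. Theorem \ref{main} is proved in Section 3. In Section 4 we look at the Frenkel-Kontorova model.

\section{Preliminaries}

Replacing $S$ by $S-c(x'-x)$, we assume that $c=0$ and drop it from the notation. We write $X_j^V(z)$, or simply $X_j(z)$, for the $j$th term of the solution of (\ref{EL}) with $(x_0,x_1)=z$. The letter $C$ denotes positive constants that may change from line to line.

A compactly supported probability measure $\sigma$ on $\mathbb{A}$ is \emph{closed} if $\int(u(x')-u(x))d\sigma=0$ for every $u\in C(\T)$. Compactly supported $F_V$-invariant probability measures are closed, and so are the equidistributed measures on periodic configurations. The rotation number of $\sigma$ is $\rot\sigma=\int(x'-x)d\sigma$, and Mather's function is
\[
\beta_V(h)=\min\Big\{\int S_V\,d\sigma\ \Big|\ \sigma\text{ closed},\ \rot\sigma=h\Big\}.
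\]
A configuration is \emph{minimal} if each of its finite segments minimizes $\sum S_V(x_j,x_{j+1})$ with fixed ends. Minimal configurations solve (\ref{EL}). A \emph{subsolution} is a function $u\in C(\T)$ whose \emph{reduced action}
\[
R(x,x')=S_V(x,x')-m(V)+u(x)-u(x')
\]
is nonnegative. For every closed measure $\sigma$,
\begin{equation}\label{red}
\int S_V\,d\sigma=m(V)+\int R\,d\sigma.
\end{equation}

We use four known facts. For the first three see \cite{Ban,MF,Mat90}, and for the last see \cite{Zav12,Zav23}.

\begin{itemize}
\item[(P1)] The function $\beta_V$ is strictly convex and superlinear, it is differentiable at every irrational number, and $\min\beta_V=m(V)$.
\item[(P2)] For $p/q$ in lowest terms, $\beta_V(p/q)$ is attained by a minimal configuration with $y_{j+q}=y_j+p$. The set $Y=\{y_j+k\ |\ j,k\in\Z\}$ has $q$ points in $[0,1)$, and $y_j+k\mapsto y_{j+1}+k$ is an increasing bijection of $Y$.
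\item[(P3)] If two distinct minimal configurations satisfy $x_j=y_j$, then $x_i-y_i$ is nonzero and of constant sign for $i>j$.
\item[(P4)] The reduced action of every subsolution vanishes on $\A(V)$, and for some subsolution it vanishes nowhere else. Lipschitz subsolutions exist, with a Lipschitz constant that is locally uniform in $(V,c)\in C^2(\T)\times\R$. The set $\A(V)$ is the graph of an increasing bijection $f=f_V$ of a closed set $A=A+1\subset\R$, with $f(x+1)=f(x)+1$.
\end{itemize}

Let $\rho(V)$ be the minimum point of $\beta_V$. It depends continuously on $V$, because $|\beta_V-\beta_{\tilde V}|\leq\|V-\tilde V\|_{C^0}$.

\begin{definition}
Let $\omega$ be irrational. A smooth potential $V$ \emph{has an $\omega$-circle} if $\rho(V)=\omega$ and $A=\R$.
\end{definition}

In this case $f$ is the lift of a circle homeomorphism. Its orbits are minimal configurations, since $R$ vanishes along them. By (\ref{red}), any invariant measure of $F_V$ on the graph of $f$ has action $m(V)$. So $f$ has rotation number $\omega$, and there is only one such measure, which we call $\mu$. In particular $|f(x)-x|\leq|\omega|+1$. We work in the band
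\[
\B=\{(x,x')\ |\ |x'-x|\leq|\omega|+2\}.
\]

\begin{lemma}\label{circle}
Let $\mathcal{V}$ be a $C^2$ bounded set of potentials having an $\omega$-circle. There are $L\geq1$ and $C$ such that:
\begin{itemize}
\item[(1)] $f_V$ and $f_V^{-1}$ are $L$-Lipschitz for all $V\in\mathcal{V}$;
\item[(2)] $|x'-f_V(x)|^2\leq CR(x,x')$ on $\B$, for all $V\in\mathcal{V}$ and all subsolutions;
\item[(3)] $V\mapsto f_V$ is continuous on $\mathcal{V}$, from the $C^2$ topology to the uniform one.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Subtract the equations (\ref{EL}) for two orbits $x_j<y_j$ of $f$. This gives
\[
b(y_1-x_1)+\tilde b(y_{-1}-x_{-1})=a(y_0-x_0),
\]
where $|a|\leq C$ and $b,\tilde b$ are averages of $-\partial_{12}S$ over segments in $\B$. Both terms on the left are positive, and (1) follows.

(2) Along an orbit of $f$ we have, for all $s$,
\[
u(x_1)-S_V(s,x_1)+m(V)\leq u(s)\leq u(x_{-1})+S_V(x_{-1},s)-m(V),
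\]
with equalities at $s=x_0$. Hence $u$ is $C^1$ and $u'(s)=\partial_2S(f^{-1}(s),s)$. Since $R(x,f(x))=0$,
\[
R(x,x')=\int_{f(x)}^{x'}\int_x^{f^{-1}(s)}\big(-\partial_{12}S(\xi,s)\big)\,d\xi\,ds.
\]
The integrand is bounded below by a positive constant, so (1) implies (2).

(3) Let $V_n\to V$ in $\mathcal{V}$. Along a subsequence, $f_{V_n}\to\tilde f$ and suitable subsolutions for $V_n$ converge to a subsolution for $V$. Its reduced action vanishes on the graph of $\tilde f$. By (2), $\tilde f=f_V$.
\end{proof}

From now on $p/q$ denotes a continued fraction convergent of $\omega$ with $p/q<\omega$ and $q$ large, and $q'>q$ is the denominator of the next convergent. Thus
\begin{equation}\label{eta}
\eta:=\omega-\frac pq\geq\frac1{2qq'}.
\end{equation}
Let $\nu$ be the equidistributed measure on a configuration given by (P2). The next lemma compares $\nu$ with $\mu$. It will matter that the exponent $5/4$ is larger than $1$.

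\begin{lemma}\label{approx}
Suppose that $V$ has an $\omega$-circle.
\begin{itemize}
\item[(1)] $\beta_V(p/q)-\beta_V(\omega)\leq Cq^{-5/4}(q')^{-2}$, with $C$ independent of $q$.
\item[(2)] The measure $\nu$ is supported in $\B$. For every Lipschitz function $Z$ on $\B\subset\mathbb{A}$,
\[
\Big|\int Z\,d\nu-\int Z\,d\mu\Big|\leq\frac{C\operatorname{Lip}(Z)}{q},
\]
where $C$ depends only on the constant $L$ of Lemma \ref{circle}.
\end{itemize}
\end{lemma}

\begin{proof}
For $x_0\in\R$ put $x_j=f^j(x_0)$, $\bar x_j=x_{j-q}+p$ and $\ell_j=x_j-\bar x_j>0$. Orbits of $f$ are ordered like those of the rotation by $\omega$. So the intervals $[\bar x_j,x_j]$, $0\leq j<q'$, have disjoint interiors modulo $1$, and
\begin{equation}\label{sum}
\sum_{0\leq j<q'}\ell_j\leq1.
\end{equation}

(1) Let $n=\lfloor q^{1/4}\rfloor$. By (\ref{sum}), after replacing $x_0$ by one of its iterates we have $\sum_{0\leq j<n}\ell_j\leq2n/q'$. Then $\ell_j\leq4/q'$ for at least $n/2$ of these indices. Choose $\frac12=\theta_0\geq\theta_1\geq\dots\geq\theta_n=-\frac12$ so that $\theta_j-\theta_{j+1}$ is at most $2/n$ when $\ell_j\leq4/q'$, and is zero otherwise. Set
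\[
y_j^\pm=\tfrac12(x_j+\bar x_j)\pm\theta_j\ell_j,\qquad 0\leq j\leq n.
\]
The segment $y^+$ goes from $x_0$ to $\bar x_n$, and $y^-$ goes from $\bar x_0$ to $x_n$. Write $\mathcal{S}$ and $\mathcal{R}$ for the sums of $S_V$ and of $R$ along a segment indexed by $0,\dots,n$. Since $\mathcal{R}(x)=\mathcal{R}(\bar x)=0$ and the terms in $u$ cancel,
\[
\mathcal{R}(y^+)+\mathcal{R}(y^-)=\mathcal{S}(y^+)+\mathcal{S}(y^-)-\mathcal{S}(x)-\mathcal{S}(\bar x)
=Q(\theta\ell)-Q(\ell/2)+O\Big(\sum_{j=0}^n\ell_j^3\Big).
\]
Here $Q$ is the Hessian of $\mathcal{S}$ at $(x+\bar x)/2$. Its matrix is tridiagonal with bounded entries, and
\[
Q(\theta\ell)=\sum_{j=0}^n\theta_j^2\ell_j(Q\ell)_j-\sum_{j=0}^{n-1}Q_{j,j+1}\ell_j\ell_{j+1}(\theta_{j+1}-\theta_j)^2.
\]
Both $x$ and $\bar x$ solve (\ref{EL}), and $\ell_{j\pm1}\leq L\ell_j$. Hence $(Q\ell)_j=O(\ell_j^2)$ for $0<j<n$. Using $\theta_0^2=\theta_n^2=1/4$ and $\mathcal{R}(y^-)\geq0$, we get
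\[
\mathcal{R}(y^+)\leq\frac{C}{n(q')^2}+\frac{Cn^3}{(q')^3}\leq Cq^{-1/4}(q')^{-2}.
\]
Continue $y^+$ by $\bar x_{n+1},\dots,\bar x_q=x_0+p$. This is one period of a periodic configuration with rotation number $p/q$ and total reduced action $\mathcal{R}(y^+)$. Now (1) follows from (\ref{red}).

(2) Let $(y_j)$ be the configuration that carries $\nu$. The orbit of $f$ through $y_j$ eventually lies above $(y_i)$, because $\omega>p/q$. By (P3), $y_{j+1}<f(y_j)$ for all $j$. Take $x_0=y_0$. Iterating this inequality forward from $y_0$, and backward from $y_q=\bar x_q$, gives $\bar x_j\leq y_j\leq x_j$ for $0\leq j\leq q$. By (\ref{sum}), $\sum_{j=0}^q|y_j-x_j|\leq1$. So $\nu$ is supported in $\B$, and
\[
\Big|q\int Z\,d\nu-\sum_{j=0}^{q-1}Z(x_j,f(x_j))\Big|\leq2\operatorname{Lip}(Z).
\]
By the Denjoy-Koksma inequality \cite{Her}, the sum differs from $q\int Z\,d\mu$ by at most the variation of $x\mapsto Z(x,f(x))$ on $\T$. This variation is at most $(1+L)\operatorname{Lip}(Z)$.
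\end{proof}

Next we show that the circle is flat, with a power gain, somewhere at every scale. The argument is a quantitative form of the comparison of slopes by positive Jacobi fields, which underlies the use of Green bundles in \cite{Arn}.

\begin{lemma}\label{flat}
Suppose that $V$ has an $\omega$-circle, and let $I$ be a compact interval with nonempty interior. There is $C$ with the following property. For each $n\geq1$ there is a point $x_*\in I$ at which all iterates of $f$ are differentiable, and
\[
|f(x)-f(x_*)-f'(x_*)(x-x_*)|\leq C\Big(\frac1n+n^3|x-x_*|\Big)|x-x_*|,\qquad\forall x\in\R.
\]
\end{lemma}

\begin{proof}
Each $f^j$, $j\in\Z$, is bi-Lipschitz and $\int_0^1(f^j)'=1$. So we can choose $x_*\in I$ such that all the numbers $\psi_j=(f^j)'(x_*)>0$ exist and $\sum_{|j|\leq n}\psi_j\leq Cn$. Let $b_j=-\partial_{12}S(f^j(x_*),f^{j+1}(x_*))$. We have $\psi_j\leq C$ for at least half of the indices in each of $[0,n)$ and $[-n,0)$, and $\psi_{j+1}\leq L\psi_j$. Therefore
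\begin{equation}\label{res}
\sum_{0\leq j<n}\frac1{b_j\psi_j\psi_{j+1}}\geq\frac nC,\qquad
\sum_{-n\leq j<0}\frac1{b_j\psi_j\psi_{j+1}}\geq\frac nC.
\end{equation}

Fix $x\neq x_*$, and put $\xi_j=(f^j(x)-f^j(x_*))/(x-x_*)>0$. Differentiating (\ref{EL}) gives the Jacobi equation $b_j\psi_{j+1}+b_{j-1}\psi_{j-1}=a_j\psi_j$. By Taylor's formula and $\xi_{j\pm1}\leq L\xi_j$, the sequence $\xi$ solves the same equation with an error of at most $C_0|x-x_*|\xi_j^2$. Thus the Wronskian $w_j=b_j(\psi_j\xi_{j+1}-\psi_{j+1}\xi_j)$ satisfies
\begin{equation}\label{wr}
|w_j-w_{j-1}|\leq C_0|x-x_*|\psi_j\xi_j^2,\qquad
\frac{\xi_{j+1}}{\psi_{j+1}}-\frac{\xi_j}{\psi_j}=\frac{w_j}{b_j\psi_j\psi_{j+1}}.
\end{equation}
Let $e=C_0|x-x_*|\sum_{|j|\leq n}\psi_j^3\leq Cn^3|x-x_*|$, and recall that $\xi_0=\psi_0=1$.

Suppose that $w_0<-2e$. Induction with (\ref{wr}) gives $\xi_j\leq\psi_j$ and $w_j\leq w_0+e\leq w_0/2$ for $0\leq j\leq n$. By (\ref{res}), $0<\xi_n/\psi_n\leq1-n|w_0|/C$, so $|w_0|\leq C/n$. If $w_0>2e$, the same induction run backward gives $0<\xi_{-n}/\psi_{-n}\leq1-nw_0/C$. In all cases $|w_0|\leq2e+C/n$. Since $w_0=b_0(\xi_1-\psi_1)$, this is the assertion.
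\end{proof}

We turn to the web formed by the level curves of the functions $X_j$. Fix an integer $N\geq2$. Let $\mathcal{P}$ be the space of real polynomials of degree at most $N-1$ in $N-1$ variables, and let
\[
J=\dim\mathcal{P}+6.
\]
Call a pair $(z,\lambda)\in\R^2\times\R$ \emph{admissible} for $V$ if $dX_j(z)(1,\lambda)\neq0$ for $2\leq j\leq J$. For such a pair, the level curve of $X_j$ through $z$ can be written near $z$ as
\[
y\mapsto z+\varphi_j(y)(1,\lambda)+(0,y),\qquad\varphi_j(0)=0.
\]
We record its jet as
\[
\gamma_j(z,\lambda)=\big(\varphi_j'(0),\dots,\varphi_j^{(N-1)}(0)\big)\in\R^{N-1}.
\]

\begin{definition}
A smooth potential $V$ is \emph{$N$-free} on an open set $\Omega\subset\R^2$ if, for each admissible pair $(z,\lambda)$ with $z\in\Omega$, the equations
\begin{equation}\label{rel}
\Phi(\gamma_j(z,\lambda))=\kappa j,\qquad2\leq j\leq J,
\end{equation}
have no solution $(\Phi,\kappa)\in\mathcal{P}\times\R$ other than $(0,0)$.
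\end{definition}

\begin{lemma}\label{free}
Suppose that $V_0$ has an $\omega$-circle. There is an open set $\Omega$ meeting the graph of $f_{V_0}$ such that $V_0$ is a $C^\infty$ limit of potentials that are $N$-free on $\Omega$.
\end{lemma}

\begin{proof}
Write $f=f_{V_0}$ and choose $x_0$ at which all iterates of $f$ are differentiable. Put $z_0=(x_0,f(x_0))$ and $\lambda_0=f'(x_0)$. The pair $(z_0,\lambda_0)$ is admissible, since $dX_j(z_0)(1,\lambda_0)=(f^j)'(x_0)>0$.

The points $x_i=f^i(x_0)$, $1\leq i<J$, are distinct modulo $1$. Take smooth cutoff functions $\vartheta_i$, equal to $1$ on an open interval around $x_i$, with small supports that are disjoint modulo $1$. For polynomials $P=(P_1,\dots,P_{J-1})$ of degree at most $N$, let $V_P$ be $V_0$ plus the periodic extension of $\sum\vartheta_iP_i$. Choose neighborhoods $\Pi$ of $P=0$ and $\Omega$ of $z_0$ so small that, for $(P,z)\in\Pi\times\Omega$, the pair $(z,\lambda_0)$ is admissible for $V_P$ and each $X_i^{V_P}(z)$ lies in the interval where $\vartheta_i=1$. Define
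\[
G:\Pi\times\Omega\to(\R^{N-1})^{J-1},\qquad G(P,z)=\big(\gamma_j(z,\lambda_0)\big)_{2\leq j\leq J},
\]
where the jets are computed for $V_P$.

We claim that $G$ is a submersion. On $\Omega$ the function $X_{i+1}$ depends only on $P_1,\dots,P_i$. So it suffices to show that $P_i\mapsto\gamma_{i+1}$ is a submersion. Near $z$ use the coordinates $(w,v)=(X_{i-1},X_i)$, which do not depend on $P_i$. With $\xi=X_{i+1}(z)$, the level curve of $X_{i+1}$ through $z$ is
\[
\partial_2S(w,v)+\partial_1S(v,\xi)+V_P'(v)=0,
\]
a graph $w=w(v)$. Vary $P_i$ in the direction of a polynomial $K$ with $K'(v_0)=0$, where $v_0=X_i(z)$. Then $\xi$ does not change, and the first variation of $w(v)$ is $-K'(v)/\partial_{12}S(w(v),v)$. The derivatives of this function at $v_0$, of orders $1,\dots,N-1$, can be prescribed freely by the choice of $K$. The passage from the jet of $w$ to $\gamma_{i+1}$ is a change of coordinates on jets of curves, independent of $P_i$. This proves the claim.

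If a curve is transverse to both $(1,\lambda_0)$ and $(1,\lambda)$, its jet for $\lambda$ is obtained from its jet $\gamma$ for $\lambda_0$ by a local diffeomorphism $T_\lambda$, and $T_\lambda(\gamma)$ is a rational function of $(\lambda,\gamma)$. Consider the semialgebraic set of all $((\gamma_j),\lambda,\Phi,\kappa)$ such that $(\Phi,\kappa)\neq(0,0)$, each $\gamma_j$ is transverse to $(1,\lambda)$, and
\[
\Phi(T_\lambda(\gamma_j))=\kappa j,\qquad2\leq j\leq J.
\]
Fix $(\lambda,\Phi,\kappa)$. If $\Phi$ is constant there is no solution. Otherwise each of the $J-1$ jets is confined to a set of codimension at least one. Hence the projection $\Sigma$ of our set to $(\R^{N-1})^{J-1}$ is semialgebraic, of codimension at least
\[
(J-1)-(\dim\mathcal{P}+2)=3.
\]
So $G^{-1}(\Sigma)$ is a finite union of submanifolds of dimension at most $\dim\Pi-1$, and its projection to $\Pi$ has measure zero. For $P$ outside this projection, $V_P$ is $N$-free on $\Omega$.
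\end{proof}

The following lemma is the central construction.

\begin{lemma}\label{web}
Suppose that $V$ has an $\omega$-circle and is $N$-free on an open set $\Omega$ meeting the graph of $f$. For every small $\delta>0$ there are smooth functions $\Theta_2,\dots,\Theta_J:\R\to\R$ and numbers $c_2,\dots,c_J$ such that:
\begin{itemize}
\item[(1)] $\Theta_j(x+1)=\Theta_j(x)+c_j$, $\ \sum_jc_j=0$ and $\sum_jjc_j=-1$;
\item[(2)] $\|\Theta_j\|_{C^k([0,1])}\leq C_k\delta^{-k}$ for all $k\geq0$;
\item[(3)] for all $z=(x,x')\in\B$,
\[
\Big|\sum_{j=2}^J\Theta_j(X_j(z))\Big|\leq C\big(\delta^{N/4}+\delta^{-2}|x'-f(x)|^2\big).
\]
\end{itemize}
The constants $C_k$ and $C$ do not depend on $\delta$.
\end{lemma}

\begin{proof}
By $N$-freeness, at each admissible pair $(z,\lambda)$ with $z\in\Omega$ the linear system
\begin{equation}\label{weights}
\sum_{j=2}^Je_j\Phi(\gamma_j(z,\lambda))=0\quad\forall\Phi\in\mathcal{P},\qquad\sum_{j=2}^Jje_j=-1
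\end{equation}
has rank $\dim\mathcal{P}+1$. Its solution of least norm, $(e_j(z,\lambda))$, is smooth on the open set of such pairs. Taking $\Phi=1$ shows that $\sum_je_j=0$.

Choose a compact interval $I$, with nonempty interior, over which the graph of $f$ lies in $\Omega$. Take $x_*$ from Lemma \ref{flat} with $n=\lfloor\delta^{-1/4}\rfloor$, and put $z_*=(x_*,f(x_*))$, $\lambda=f'(x_*)$. Although $(z_*,\lambda)$ depends on $\delta$, it stays in the compact set of admissible pairs
\[
\big\{(z,\lambda)\ \big|\ z\in\operatorname{graph}f|_I,\ \ |\lambda|\leq L,\ \ dX_j(z)(1,\lambda)\geq L^{-j}\ \ (2\leq j\leq J)\big\}.
\]
Introduce coordinates $(s,y)$ by $z=z_*+s(1,\lambda)+(0,y)$. By compactness there is $a>0$, independent of $\delta$, such that the box $|s|,|y|\leq a$ lies in $\Omega$ and $\partial_sX_j\geq L^{-j}/2$ on it. We may also assume that the functions $e_j(v)=e_j(z_*+v(1,\lambda),\lambda)$, $|v|\leq a$, are bounded in each $C^k$ independently of $\delta$.

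Fix a smooth function $\chi$ supported in $[-1,1]$ with $\int\chi=1$, and let $\chi_\delta(v)=\delta^{-1}\chi(v/\delta)$. Define
\[
g_j(x)=\int\chi_\delta(v)e_j(v)\mathbf{1}_{\{X_j(v,0)<x\}}\,dv,\qquad c_j=\int\chi_\delta(v)e_j(v)\,dv,
\]
where $X_j$ is expressed in the coordinates $(s,y)$. The function $g_j$ is smooth, with $\|g_j\|_{C^k}\leq C_k\delta^{-k}$. It equals $0$ to the left of $f^j(x_*)-C\delta$ and equals $c_j$ to the right of $f^j(x_*)+C\delta$. Moreover $\sum c_j=0$ and $\sum jc_j=-1$. Put
\[
E(z)=\sum_{j=2}^Jg_j(X_j(z)).
\]

We claim that $E$ vanishes to order $N$ along $\{y=0\}$. Write the level curve of $X_j$ through $(v,0)$ as $s=v+\varphi_j(v,y)$. Let $\zeta$ be a smooth function supported in $(-a,a)$, and let $H(v)=\int_v^\infty\zeta$. For small $y$, the inequality $X_j(v,0)<X_j(s,y)$ means that $s>v+\varphi_j(v,y)$. Therefore
\[
\int E(s,y)\zeta(s)\,ds=\int\chi_\delta(v)\sum_{j=2}^Je_j(v)H\big(v+\varphi_j(v,y)\big)\,dv.
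\]
For $k<N$, the $k$th derivative of $H(v+\varphi_j(v,y))$ at $y=0$ is the value at $\gamma_j(z_*+v(1,\lambda),\lambda)$ of a polynomial in $\mathcal{P}$ that does not depend on $j$. By (\ref{weights}), the $k$th derivative of the right-hand side vanishes at $y=0$. As $\zeta$ is arbitrary, $\partial_y^kE(s,0)=0$ for $k<N$, which is the claim. By Taylor's formula,
\begin{equation}\label{taylor}
|E(s,y)|\leq C(|y|/\delta)^N,\qquad|s|,|y|\leq a.
\end{equation}

Now let $z=(x,x')\in\R^2$ lie in the band $\B$, and put $d=|x'-f(x)|$. We show that
\begin{equation}\label{Eb}
|E(z)|\leq C(\delta^{N/4}+\delta^{-2}d^2).
\end{equation}
If $d\geq\delta$, this holds because $E$ is bounded. Let $d<\delta$, so that $|X_j(z)-f^j(x)|\leq C\delta$. If $|x-x_*|>C_1\delta$, with $C_1$ a large constant, then either all $g_j(X_j(z))$ equal $0$ or all equal $c_j$. Hence $E(z)=0$. If $|x-x_*|\leq C_1\delta$, Lemma \ref{flat} gives $|y|\leq d+C\delta^{5/4}$, and (\ref{Eb}) follows from (\ref{taylor}).

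Finally set
\[
\Theta_j(x)=\sum_{k\in\Z}\big(g_j(x+k)-c_j\mathbf{1}_{\{k\geq0\}}\big).
\]
These functions satisfy (1) and (2), and $\sum_j\Theta_j(X_j(z))=\sum_kE(z+(k,k))$. On $\B$ the differences $X_j(z)-x$ are bounded, so the last sum has a bounded number of nonzero terms. Thus (3) follows from (\ref{Eb}).
\end{proof}

\section{Proof of the main result}

\noindent\emph{Proof of Theorem \ref{main}.} It suffices to show that $\mathcal{O}_c$ is open in $C^2(\T)$ and that its smooth elements are dense in $C^\infty(\T)$. We proceed in five steps. Steps 1 and 2 are known \cite{DST1,DST2}, and we include them for completeness.

\vskip0.1cm

Step 1. \emph{The condition $V\in\mathcal{O}_c$ is open in $(V,c)$.} We confine minimizers to a neighborhood of the periodic orbit by compactness, as is done for flows in \cite{CI} and \cite[Section 2]{WY}.

Let $\A(V,0)$ be a hyperbolic periodic orbit $\Gamma$, and let $(V_n,c_n)\to(V,0)$ in $C^2(\T)\times\R$. By (P4), along a subsequence, subsolutions for $(V_n,c_n)$ converge to a subsolution for $(V,0)$, with reduced action $R$. By (H3) the sets $\A(V_n,c_n)$ stay in a compact set. Let $z$ be a limit of points of these sets. Then the whole $F_V$-orbit of $z$ lies in the compact set $\{R=0\}$.

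If this orbit accumulates at a point, we can close it up between two nearby passages. This gives a periodic configuration through that point with arbitrarily small reduced action. So both limit sets of $z$ lie in $\A(V,0)$, and hence equal $\Gamma$. Closing up between passages near one point of $\Gamma$, in the far past and in the far future, now shows that $z\in\A(V,0)=\Gamma$.

Thus, for large $n$, the nonempty invariant set $\A(V_n,c_n)$ lies in a small neighborhood of $\Gamma$. Since $F_{V_n}\to F_V$ in $C^1$ near $\Gamma$, the only orbit of $F_{V_n}$ that stays in this neighborhood is the hyperbolic continuation of $\Gamma$. So $V_n\in\mathcal{O}_{c_n}$.

\vskip0.1cm

Step 2. \emph{If $V$ is smooth and $\rho(V)$ is rational, then $V$ is a $C^\infty$ limit of elements of $\mathcal{O}_0$.} By (P2), $\A(V)$ contains a periodic orbit $\Gamma$. Let $\Psi\in C^\infty(\T)$ be nonnegative, vanish exactly on the projection of $\Gamma$, and have $\Psi''>0$ there. For $\varepsilon>0$ we have $m(V+\varepsilon\Psi)=m(V)$. Take a subsolution for $V$ whose reduced action $R$ vanishes only on $\A(V)$. It is also a subsolution for $V+\varepsilon\Psi$, with reduced action $R+\varepsilon\Psi$. Since $\A(V)$ is a graph, (P4) gives $\A(V+\varepsilon\Psi)=\Gamma$.

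By minimality, the second variation of the action of $S_V$ along $\Gamma$ is nonnegative on finitely supported sequences $\xi$. So that of $S_{V+\varepsilon\Psi}$ is at least $\varepsilon'\sum\xi_j^2$, for some $\varepsilon'>0$. The truncations of a bounded Jacobi field have bounded second variation, so every bounded Jacobi field is square summable. An eigenvalue of modulus one would give a nonzero complex Jacobi field with $|\xi_j|$ periodic, which is impossible. Hence $\Gamma$ is hyperbolic for $V+\varepsilon\Psi$.

\vskip0.1cm

It remains to show that the potentials with rational $\rho(V)$ are dense in $C^\infty(\T)$. Suppose not. Then there are an integer $r\geq2$ and a ball
\[
U=\{V\in C^\infty(\T)\ |\ \|V-V_0\|_{C^r}<\varepsilon_0\}
\]
on which $\rho$ takes only irrational values. Since $\rho$ is continuous and $U$ is convex, there is an irrational number $\omega$ such that
\begin{equation}\label{hyp}
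\beta_V(h)\geq\beta_V(\omega)=m(V),\qquad\forall V\in U,\ \forall h\in\R.
\end{equation}
We shall contradict (\ref{hyp}).

\vskip0.1cm

Step 3. \emph{Every $V\in U$ has an $\omega$-circle.} Here we use the local coboundary argument of \cite{DST1}, with a strict subsolution in place of hyperbolicity. Suppose that $A\neq\R$, and let $(a,a^+)$ be a gap of $A$. Then $(f(a),f(a^+))$ is also a gap. Choose smooth functions $\Theta$ and $\tilde\Theta$ such that $\Theta(x)-x$ and $\tilde\Theta(x)-x$ are $1$-periodic, $\Theta=0$ near $[a^+-1,a]$, and $\tilde\Theta=0$ near $[f(a^+)-1,f(a)]$.

The function $\Theta(x)-\tilde\Theta(x')$ on $\mathbb{A}$ vanishes near $\A(V)$ and grows at most linearly. Take a reduced action $R$ that is positive off $\A(V)$. By (H3), $|\Theta(x)-\tilde\Theta(x')|\leq KR(x,x')$ for some $K>0$. So the potential $W=\Theta-\tilde\Theta$ satisfies
\[
\Big|\int W\,d\sigma-\rot\sigma\Big|\leq K\int R\,d\sigma
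\]
for every closed measure $\sigma$. Fix $0<t\leq1/K$ with $V+tW\in U$. By (\ref{red}),
\[
\beta_{V+tW}(\omega)\geq m(V)+t\omega,\qquad
\beta_{V+tW}(h)\leq m(V)+th+2\big(\beta_V(h)-m(V)\big).
\]
By (P1), $\beta_V(h)-m(V)=o(|h-\omega|)$. For $h$ slightly smaller than $\omega$, this contradicts (\ref{hyp}).

From now on Lemma \ref{circle} applies with $\mathcal{V}=U$. The symbol $o(\cdot)$ refers to $q\to\infty$ along the convergents $p/q<\omega$.

\vskip0.1cm

Step 4. \emph{We have $q'\leq Cq^{r+2}$.} Let $\nu$ and $Y$ be the measure and the set given by (P2) for $V_0$ and $p/q$. Put $D=\beta_{V_0}(p/q)-m(V_0)$. Choose a gap $(w,w^+)$ of $Y$ of length at least $1/q$. Let $(y,y^+)$ be the gap that is sent to it by the bijection in (P2). The points $(y,w)$ and $(y^+,w^+)$ are atoms of $\nu$ of mass $1/q$. By (\ref{red}), Lemma \ref{circle}(2) and Lemma \ref{approx},
\[
|w-f_{V_0}(y)|+|w^+-f_{V_0}(y^+)|\leq C\sqrt{qD}=o(1/q).
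\]
So $y^+-y\geq1/(2Lq)$ for large $q$.

Let $\ell=1/(8Lq)$. Choose smooth nondecreasing functions $\Theta$ and $\tilde\Theta$ such that $\Theta(x)-x$ and $\tilde\Theta(x)-x$ are $1$-periodic,
\[
\Theta=0\ \text{ on }[y+\ell-1,\,y],\qquad\tilde\Theta=0\ \text{ on }[w^+-1,\,w^+-\ell],
\]
and $W=\Theta-\tilde\Theta$ satisfies $\|W\|_{C^0}\leq C$, $\|W\|_{C^r}\leq Cq^r$. On the support of $\nu$ we have $\Theta(x)=\tilde\Theta(x')$, so $\int W\,d\nu=p/q$.

Put $t=q^{-r-2}$. For large $q$ the potential $V=V_0+tW$ lies in $U$. Let $f$ and $\mu$ be its circle map and its minimizing measure. Since $\int S_V\,d\nu-m(V)\leq D+Ct$, Lemma \ref{circle}(2) gives
\[
|w-f(y)|\leq C\sqrt{q(D+t)}=o(1/q).
\]
For $x\in[y+\ell-1,y+\ell]$ it follows that $f(x)\leq f(y)+L\ell\leq w^+-\ell$, and hence $\tilde\Theta(f(x))\leq0\leq\Theta(x)$. By periodicity, $\Theta\geq\tilde\Theta\circ f$ everywhere. So $\int W\,d\mu\geq\omega$, and
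\[
m(V_0)+t\omega\leq\int S_V\,d\mu=m(V)\leq\int S_V\,d\nu=m(V_0)+D+t\frac pq.
\]
Thus $t\eta\leq D$. By (\ref{eta}) and Lemma \ref{approx}(1), $q'\leq Cq^{r+2}$. In particular,
\begin{equation}\label{dioph}
\eta\geq C^{-1}q^{-r-3}.
\end{equation}

\vskip0.1cm

Step 5. \emph{The contradiction.} Let $N=120r(r+4)$. By Lemma \ref{free} and Lemma \ref{circle}(3), some $V\in U$ is $N$-free on an open set meeting the graph of $f_V$. Fix this $V$ and a reduced action $R$ for it. Constants may now depend on $V$ and $N$, but not on $q$. Put
\[
D=\beta_V(p/q)-m(V),\qquad\delta=q^{-1/(30r)},\qquad\tau=\frac{q^{-1/5}}{q'}.
\]
Note that $\delta^{-2}\leq\delta^{-r}=q^{1/30}$ and $\delta^{N/4}=q^{-r-4}$. From (\ref{eta}), (\ref{dioph}), Lemma \ref{approx}(1) and $q'>q$ we obtain
\begin{equation}\label{small}
\tau\delta^{-r}=o(1),\qquad D=o(\tau\eta),\qquad
\delta^{N/4}+\delta^{-2}D+\tau^2\delta^{-6}+\frac{\tau\delta^{-4}}q=o(\eta).
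\end{equation}

Take the functions $\Theta_j$ of Lemma \ref{web}. For $0\leq t\leq\tau$ define
\[
W=\sum_{j=2}^J\Theta_j,\qquad X_j^t=X_j^{V+tW},\qquad E_t=\sum_{j=2}^J\Theta_j\circ X_j^t.
\]
Because $\sum c_j=0$, the function $W$ is a smooth potential and $E_t$ is a function on $\mathbb{A}$. We have $\|tW\|_{C^r}\leq C\tau\delta^{-r}$, so $V+tW\in U$ for large $q$. Let $\mu_t$ be the invariant measure on the $\omega$-circle of $V+tW$, and let $\nu_t$ be a measure given by (P2) for $V+tW$ and $p/q$. Both are supported in $\B$.

The function $\Theta_j(x)-c_jx$ is periodic. So, for any $F_{V+tW}$-invariant probability measure $\sigma$ on $\B$,
\[
\int\big(\Theta_j\circ X_j^t-\Theta_j\circ X_0^t\big)d\sigma=jc_j\rot\sigma.
\]
Summing over $j$ gives
\begin{equation}\label{imit}
\int W\,d\sigma=\rot\sigma+\int E_t\,d\sigma.
\end{equation}
We have to show that the last term is nearly the same for $\mu_t$ and $\nu_t$.

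Lemma \ref{web}(3) and Lemma \ref{circle}(2) give
\begin{equation}\label{E0}
|E_0|\leq C(\delta^{N/4}+\delta^{-2}R)\qquad\text{on }\B.
\end{equation}
By (\ref{EL}), $X^t_{j+1}$ is a fixed smooth function of $X^t_{j-1}$, $X^t_j$ and $tW'(X^t_j)$. Since $\|tW'\|_{C^1}\leq Ct\delta^{-2}=o(1)$, induction on $j\leq J$ yields $\|X_j^t-X_j^0\|_{C^1(\B)}\leq Ct\delta^{-2}$. With Lemma \ref{web}(2), this gives
\begin{equation}\label{Et}
\|E_t-E_0\|_{C^1(\B)}\leq Ct\delta^{-4}.
\end{equation}

Let $\sigma_t$ stand for either of the families $\mu_t$ and $\nu_t$. The measure $\sigma_t$ minimizes the action of $S_{V+tW}$ among closed measures with its rotation number, and $\sigma_0$ is a competitor. By (\ref{red}) and (\ref{imit}),
\[
\int R\,d\sigma_t+t\int E_t\,d\sigma_t\leq\int R\,d\sigma_0+t\int E_0\,d\sigma_0.
\]
Here $\int R\,d\sigma_0\leq D$. Inserting (\ref{E0}) and (\ref{Et}), we find
\[
\int R\,d\sigma_t\leq D+C\tau\Big(\delta^{N/4}+\delta^{-2}D+\delta^{-2}\int R\,d\sigma_t+\tau\delta^{-4}\Big).
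\]
As $\tau\delta^{-2}=o(1)$, it follows that $\int R\,d\sigma_t\leq C(D+\tau\delta^{N/4}+\tau^2\delta^{-4})$. By (\ref{E0}) and (\ref{small}),
\begin{equation}\label{first}
\int|E_0|\,d\sigma_t\leq C(\delta^{N/4}+\delta^{-2}D+\tau^2\delta^{-6})=o(\eta).
\end{equation}
Next apply Lemma \ref{approx}(2) to the potential $V+tW$ and the function $Z=E_t-E_0$. By (\ref{Et}) and (\ref{small}),
\begin{equation}\label{second}
\Big|\int(E_t-E_0)\,d\nu_t-\int(E_t-E_0)\,d\mu_t\Big|\leq\frac{C\tau\delta^{-4}}q=o(\eta).
\end{equation}
Both estimates are uniform in $t\in[0,\tau]$. From (\ref{imit}), (\ref{first}) and (\ref{second}), for large $q$,
\[
\int W\,d\nu_t-\int W\,d\mu_t=\frac pq-\omega+o(\eta)\leq-\frac\eta2,\qquad0\leq t\leq\tau.
\]

The functions $t\mapsto\beta_{V+tW}(p/q)$ and $t\mapsto\beta_{V+tW}(\omega)$ are concave, being minima of affine functions. The numbers $\int W\,d\nu_t$ and $\int W\,d\mu_t$ are supergradients of them at $t$. Integrating over $[0,\tau]$, we obtain
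\[
\beta_{V+\tau W}(p/q)-\beta_{V+\tau W}(\omega)\leq D-\frac{\tau\eta}2.
\]
By (\ref{small}) the right-hand side is negative for large $q$. This contradicts (\ref{hyp}) and proves the theorem. \hfill$\Box$

\section{An example}

The following example illustrates the theorem and explains two features of its proof.

\begin{example}
Let $S(x,x')=\frac12(x'-x)^2$. Up to a constant, the action in the class $c$ is the energy of the Frenkel-Kontorova chain with natural spacing $c$ and substrate potential $V$:
\[
\sum_j\Big(\frac12(x_{j+1}-x_j-c)^2+V(x_j)\Big).
\]
\end{example}

For each fixed $c$, Theorem \ref{main} says that the chain has a commensurate ground state for an open and dense set of smooth substrates. Now suppose that $|c-p/q|\geq\kappa q^{-2}$ for all rationals $p/q$, with $\kappa>0$. For $V=0$ the Aubry set is the circle $x'=x+c$. By Moser's twist theorem, $F_V$ still has an invariant circle with rotation number $c$ for every sufficiently small smooth $V$. For $V\in\mathcal{O}_c$, that circle belongs to another cohomology class.

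We first check that no periodic orbit of $F_0$ can be made minimizing by a $C^4$ small potential; compare \cite{Mas}. Let $\nu$ be the equidistributed measure on $x_j=x_0+jp/q$, with $p/q$ in lowest terms. If $\nu$ is minimizing for $V$, comparison with the Lebesgue measure on the circle $x'=x+c$ gives
\[
\frac{\kappa^2}{2q^4}\leq\frac12\Big(c-\frac pq\Big)^2\leq\int_0^1V\,dx-\int V\,d\nu\leq\sum_{k\neq0}|\hat V(kq)|\leq\frac{\|V^{(4)}\|_{C^0}}{q^4}.
\]
So $\|V^{(4)}\|_{C^0}\geq\kappa^2/2$. For twist maps, the proof of Theorem \ref{old} in \cite{DST2} selects a periodic orbit of the given map and adds a potential that preserves it. At $V=0$ this cannot be done in the $C^4$ topology.

Secondly, the freeness assumption in Lemma \ref{web} cannot be dropped. For $V=0$ we have $X_j(x,x')=x+j(x'-x)$. With $\lambda=1$ this gives $\varphi_j(y)=-jy$, so (\ref{rel}) has a nonzero solution. Suppose that functions $\Theta_j$ satisfied the conclusions of Lemma \ref{web}. By (1) of that lemma,
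\[
\int_0^1\sum_j\Theta_j(x+jh)\,dx=\mathrm{const}-h.
\]
Applying (3) with $h=c$ and with $h=c+\delta^3$, we would get $\delta^3\leq C(\delta^{N/4}+\delta^4)$. This is false for $N>12$ and small $\delta$. The preliminary perturbation of Lemma \ref{free} removes this degeneracy.

\end{document}
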